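\documentclass[10pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{deff}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\An}{\mathbb A}
\newcommand{\Kob}{\mathcal K}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\X}{\mathcal X}
\newcommand{\A}{\mathcal A}
\newcommand{\W}{\mathcal W}
\newcommand{\Fl}{\operatorname{Fl}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ls}{\lesssim}
\newcommand{\p}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title[Global existence for critical wave maps]{On global existence for wave maps at critical regularity outside of nontrapping obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}
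\maketitle

\section{Introduction}

In this paper we show that wave maps outside a smooth nontrapping obstacle $\Kob\subset\R^3$ remain smooth for all time, and scatter, provided that their data are small in the critical Sobolev norm. No weighted norm needs to be small, no symmetry or convexity is assumed, and the target may be any compact manifold.

Let $\Kob$ be compact with smooth boundary, and suppose that $\Omega=\R^3\setminus\Kob$ is connected. Let $\M$ be a compact Riemannian manifold without boundary, isometrically embedded in a Euclidean space with second fundamental form $\mathrm{II}$, and fix $p\in\M$. The problem is
\begin{equation}\label{wm}
\begin{cases}
\square\phi=\mathrm{II}_\phi(\p^\alpha\phi,\p_\alpha\phi),\quad (t,x)\in\R_+\times\Omega,\\
\phi(t,\cdot)|_{\p\Omega}=p,\\
\phi(0,\cdot)=\phi_0,\quad \p_t\phi(0,\cdot)=\phi_1,
\end{cases}
\end{equation}
where $\square=\p^\alpha\p_\alpha=\p_t^2-\Delta$. The nonlinearity is built from the null form $\p_tu\,\p_tv-\nabla u\cdot\nabla v$. We write $\p=(\p_t,\nabla)$.

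The norm left invariant by the scaling of \eqref{wm} is that of $\dot H^{3/2}\times\dot H^{1/2}$. Since the obstacle fixes a unit of length, we shall measure frequencies below one by the energy. Let $E_1$ be the completion of $C_0^\infty(\Omega)\times C_0^\infty(\Omega)$ in the norm $\|\nabla f_0\|_2+\|f_1\|_2$, and put
\[
E_2=\{(f_0,f_1)\in E_1:\ \nabla f_0\in H^1,\ f_1\in H^1_0\},\qquad E_{3/2}=(E_1,E_2)_{1/2,2}.
\]
The Dirichlet--Sobolev space $H^{3/2}_D\times H^{1/2}_D$ embeds continuously in $E_{3/2}$, and the norm of $E_{3/2}$ controls $\|(\nabla f_0,f_1)\|_{H^{1/2}(\Omega)}$.

\begin{deff}
A smooth map $(\phi_0,\phi_1):\overline\Omega\to T\M$ is \emph{admissible} if it equals $(p,0)$ for large $x$, if $\phi_0=p$ on $\p\Omega$, and if all the derivatives $\p_t^k\phi(0,\cdot)$, $k\ge1$, computed formally from \eqref{wm}, vanish on $\p\Omega$.
\end{deff}

Here is our main result.

\begin{theorem}\label{main}
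Let $\Kob$ be nontrapping. There are $\varepsilon_0>0$ and $C$, depending only on $\Kob$ and $\M$, such that if $(\phi_0,\phi_1)$ is admissible and
\begin{equation}\label{small}
\varepsilon=\|(\phi_0-p,\phi_1)\|_{E_{3/2}}\le\varepsilon_0,
\end{equation}
then \eqref{wm} has a unique solution $\phi\in C^\infty(\R_+\times\overline\Omega;\M)$. It satisfies
\begin{equation}\label{bounds}
\sup_t\|(\phi-p,\p_t\phi)(t)\|_{E_{3/2}}+\|\phi-p\|_{L^4_tL^\infty_x}\le C\varepsilon.
\end{equation}
Moreover, there is a finite energy solution $v:\R^{1+3}\to T_p\M$ of $\square v=0$ with
\begin{equation}\label{scatter}
\lim_{t\to\infty}\|\p(\phi-v)(t)\|_{H^{1/2}(\Omega)}=0.
\end{equation}
\end{theorem}

The exponent $3/2$ cannot be lowered. If $\M=S^3$, one can localize and rescale Shatah's self-similar solution \cite{Sh} to get admissible data that lead to blowup and are arbitrarily small in $H^s\times H^{s-1}$, for any given $1\le s<3/2$.

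Our starting point is the paper of Keel, Smith and Sogge \cite{KSS1}. They proved global existence for null form systems outside a strictly convex obstacle, for data that are small in a weighted $H^2\times H^1$ norm. Their proof combines the conformal method with the version in \cite{SS1} of the Klainerman--Machedon estimate \cite{KM}. Later work, such as \cite{KSS2} and \cite{MS}, treats quasilinear equations and much more general obstacles, but requires smallness of many weighted derivatives. These papers allow all the standard null forms, whereas we use the geometry of \eqref{wm}. Equivariant wave maps outside a ball are understood even for large data \cite{LS}, \cite{KLLS}; there the symmetry makes the equation one-dimensional and subcritical.

Without an obstacle, the critical problem was solved by Tataru \cite{Tat1} in Besov spaces. In Sobolev spaces it was solved by Tao \cite{Tao1} for spheres, by Krieger \cite{Kr} for surfaces, and by Tataru \cite{Tat2} for general targets. For variable coefficients we mention the critical result of Lawrie \cite{L} in four dimensions and the subcritical result of Gavrus, Jao and Tataru \cite{GJT} in two. We know of no published result at critical regularity for the exterior problem in three dimensions.

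Convexity plays no role in our arguments, and the nontrapping hypothesis matters only for large times.

\begin{theorem}\label{main2}
Let $\Kob$ be any smooth compact obstacle with connected complement, and let $T<\infty$. There are $\varepsilon_0>0$ and $C$, now depending also on $T$, such that admissible data satisfying \eqref{small} give a unique smooth solution on $[0,T]\times\overline\Omega$, and \eqref{bounds} holds there.
\end{theorem}

There are two difficulties. Near a general boundary some of the Euclidean Strichartz estimates are false \cite{I}, and there are no plane waves from which to build the null frame spaces of \cite{Tat1} and \cite{Tao1}. Also, at critical regularity \eqref{wm} has to be renormalized, and this must be done without disturbing the boundary condition.

For the first difficulty we reflect across the boundary, as in \cite{SS3} and \cite{BSS}, which produces a Lipschitz metric. We then replace the null frame spaces by a flux norm. It tests each angular sector of a wave against all weights whose integrals along the approximate rays of that sector are bounded. The square of a wave in one sector is essentially such a weight for a transversal sector, so the norm yields bilinear estimates by itself. From these we obtain an analog of Tao's trilinear estimate \cite{Tao1}, with its gain in the ratio of the low frequencies, for every Lipschitz metric.

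Several ingredients here come from earlier work. Angular decomposition and energy flux were used for Lipschitz metrics by Koch, Smith and Tataru \cite{KST1}, \cite{KST2}. Bilinear estimates were derived from energy fluxes or virial identities in \cite{KRT}, \cite{PV} and \cite{GJT}. The space $V^2$ is taken from \cite{KT} and \cite{HHK}, and was applied to wave maps in \cite{CH}.

For the second difficulty we join $\phi$ to the constant map by a family of exact solutions with regularized data, and we use a frame that is parallel along the family. This combines Tataru's use of the linearized equation in \cite{Tat2} with the idea behind Tao's caloric gauge \cite{Tao2}. In this frame only the favorable trilinear terms occur.

As in \cite{KSS1} and \cite{SS2}, we pass from short times to all times by means of local energy decay. The following classical result is the only consequence of nontrapping that we use.

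\begin{theorem}[\cite{MRS}, \cite{Me}]\label{decay}
Let $\Kob$ be nontrapping and fix a ball $B\supset\Kob$. There are $c,C>0$ such that every solution of $\square z=0$, $z|_{\p\Omega}=0$, with data in $H^1_0\times L^2$ supported in $B$, satisfies
\[
\|(z,\p z)(t)\|_{L^2(B\cap\Omega)}\le Ce^{-ct}\|\p z(0)\|_2.
\]
\end{theorem}

We shall apply it in terms of the norm
\[
\|z\|_{LE}^2=\sum_{n\ge0}\ \sup_{n\le t\le n+1}\|\jx^{-2}(z,\p z)(t)\|_2^2 .
\]

\begin{proposition}\label{led}
If $\Kob$ is nontrapping, $\square z=f$, $z|_{\p\Omega}=0$, and $f$ is supported in a fixed ball, then
\begin{equation}\label{LE}
\|z\|_{LE}\le C\bigl(\|(z,\p_tz)(0)\|_{E_1}+\|f\|_{L^2L^2}\bigr).
\end{equation}
\end{proposition}

Without the obstacle this follows from Huygens' principle and the bound $\|(z,\p z)\|_{L^2(\R\times B)}\le C\|\p z(0)\|_2$ for free waves on unit balls (see \cite{SS2}). With the obstacle, subtract a free wave that has been cut off near $\Kob$. The remainder has compactly supported data and forcing, so Theorem \ref{decay} and Duhamel's formula control it on a ball. A second cutoff reduces the region outside the ball to the free case.

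The plan of the paper is the following. Section 2 introduces the flux norms and states the main estimate, which concerns Lipschitz metrics on a unit time interval. Its linear, bilinear and quadrilinear parts are proved in Sections 3, 4 and 5, and they are assembled in Section 6. In Section 7 we estimate linearized wave maps outside the obstacle, and in Section 8 we deduce the two existence theorems.

\section{Flux Norms and the Main Estimate}

In Sections 2--6, $g=(g^{ij}(x))$ is a bounded, uniformly positive, real symmetric Lipschitz matrix on $\R^3$, and $I$ is an interval of length at most $3$. Implicit constants depend only on $g$, and $\|\cdot\|_q$ is a norm in $x$. Set
\[
P=\p_t^2-\p_ig^{ij}\p_j,\qquad Q(u,v)=\p_tu\,\p_tv-g^{ij}\p_iu\,\p_jv,
\]
so that
\begin{equation}\label{leib}
P(uv)=uPv+vPu+2Q(u,v).
\end{equation}

For dyadic $\la\ge1$ let $\An^j_\la=\{2^{-j}\la\le|\xi|\le2^j\la\}$, with the lower bound omitted if $\la=1$. Fix a Littlewood--Paley decomposition $1=\sum\Delta_\la$ with symbols supported in $\An^1_\la$, and multipliers $\Delta^j_\la$ whose symbols equal $1$ on $\An^j_\la$ and are supported in $\An^{j+1}_\la$. These symbols are real and even, and for $\la>1$ they are dilates of fixed functions. The spectrum of a function is the support of its spatial Fourier transform.

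Let $\rho(x,\xi)=(g^{ij}\xi_i\xi_j)^{1/2}$ and $V=\nabla_\xi\rho$. For $\la>1$ let $H=H_\la$ be the self-adjoint part of $\rho(x,D)\Delta^8_\la$, and let $B=B_\la=\Delta_\la^2\,\rho^{-1}(x,D)\Delta^8_\la$. Let $H_1=B_1=1$. These operators preserve real functions.

We say that an operator is of class $\mathcal O_\la$ if it is a rapidly convergent sum of products of bounded Lipschitz functions and multipliers $m(D/\la)$, $m\in C_0^\infty$. Expansion in Fourier series in $\xi$ shows that $\la^{-1}H$ and $\la B$ are of this class. Since $[c,m(D/\la)]=O(\la^{-1})$ on $L^2$ when $c$ is Lipschitz, we have
\begin{equation}\label{calc}
HB=1+O(\la^{-1}),\qquad H+B\p_ig^{ij}\p_j=O(1),\qquad H^2+\p_ig^{ij}\p_j=O(\la).
\end{equation}
The first two relations hold on functions with spectrum in $\An^2_\la$. The third, as well as $H=\rho(x,D)+O(1)$ for $\la>1$, holds on functions with spectrum in $\An^7_\la$.

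We shall choose constants $1\ll C_0\ll C_1\ll\theta_0^{-1}$, in this order, with $\theta_0$ dyadic. Let $\theta$ be dyadic with $\la^{-1/3}\le\theta\le\theta_0$, and let $\ka$ run over a maximal $\theta$-separated set of unit vectors. Decompose $\Delta^4_\la=\sum_\ka\Pi_\ka$ by a smooth angular partition of unity, with $|\xi/|\xi|-\ka|\le2\theta$ on the support of $\Pi_\ka$. Let $\tilde\Pi_\ka$ be a slightly wider multiplier, equal to $1$ within distance $c\theta\la$ of that support. These multipliers are adapted to boxes of size $\la\times\theta\la\times\theta\la$, so their kernels are bounded by a multiple of
\[
k_\ka(y)=\theta^2\la^3(1+\la|y\cdot\ka|+\theta\la|y|)^{-10}.
\]

\begin{deff}
Let $J$ be an interval of length $\theta$. A \emph{$(\ka,C)$-curve} is a Lipschitz map $\Gamma:J\to\R^3$ with $|\Gamma'-V(\Gamma,\ka)|\le C\theta$. The class $\W_\ka(C)$ consists of the Borel functions $W$ on $J\times\R^3$ such that
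\begin{equation}\label{temp}
0\le W\le\theta^2\la,\qquad W(t,x+y)\le(1+\theta\la|y|)^4\,W(t,x),
\end{equation}
and $\int_JW(t,\Gamma(t))\,dt\le1$ for every $(\ka,C)$-curve.
\end{deff}

For $v:I\to L^2$, extended by zero, define
\begin{gather*}
\Fl_{\theta,J}(v)^2=\sum_\ka\ \sup_{W\in\W_\ka(2C_0)}\iint W\,|\Pi_\ka v|^2\,dx\,dt,\\
\|v\|_{V^2}^2=\sup_{t_0<\dots<t_k}\sum_j\|e^{it_{j+1}H}v(t_{j+1})-e^{it_jH}v(t_j)\|_2^2,\\
\|v\|_{S_\la}=\|v\|_{V^2}+\sup_{\theta,J}\Fl_{\theta,J}(v),\qquad
\|f\|_{N_\la}=\sup_{\|v\|_{S_\la}\le1}\Bigl|\int_I\langle f,v\rangle\,dt\Bigr|.
\end{gather*}
The flux term is absent if $\la<\theta_0^{-3}$. Note that $\|v\|_{L^\infty L^2}\le\|v\|_{V^2}$, and hence $\|f\|_{N_\la}\le\|f\|_{L^1L^2}$. The spaces for the second order equation are given by
\[
\|F\|_\N=\Bigl(\sum_\la\|\Delta_\la F\|_{N_\la}^2\Bigr)^{1/2}+\|F\|_{L^2H^{-1/2}},\qquad
\|u\|_\X=\|(u,\p u)\|_{L^\infty L^2}+\|Pu\|_\N .
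\]
In particular $\|F\|_\N\ls\|F\|_{L^2L^2}$.

Far from the obstacle we shall need a little more at low frequencies. Given $\mu_0\ge1$, let $\|F\|_{\N^+}$ be the infimum, over decompositions $F=F'+F''$, of
\[
\Bigl(\sum_\la\|\Delta_\la F'\|_{N_\la}^2\Bigr)^{1/2}+\sum_{\la\le\mu_0}\|\Delta_\la F'\|_{N_\la}+\|F''\|_{L^1L^2}+\|F\|_{L^2H^{-1/2}}.
\]
This dominates $\|F\|_\N$. For real $\mu\ge1$ set
\begin{align*}
\|u\|_{(\mu)}&=\mu^{1/2}\|u\|_\X+\mu^{-1/2}\|\p u\|_\X,\\
\|F\|_{[\mu]}&=\mu^{1/2}\|F\|_{\N^+}+\mu^{-1/2}\bigl(\|\p F\|_{\N^+}+\|F\|_{L^\infty L^2}\bigr).
\end{align*}
Thus $\|u\|_{(\mu)}$ is the critical norm of a wave whose frequencies lie mostly near $\mu$.

Finally we need an algebra of coefficients. We say that $\|a\|_{\A_\la}\le1$ if
\[
|a|\le1,\qquad \|\p a\|_{L^4L^{12}\cap L^\infty L^6}\le\la^{1/2},
\]
and if for every $\nu>0$ there is a function $a_\nu$ with
\begin{equation}\label{approx}
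|a_\nu|\le1,\qquad\|\p a_\nu\|_{L^4L^{12}}\le\nu^{1/2},\qquad\|a-a_\nu\|_{L^4L^\infty}\le\nu^{-1/4}.
\end{equation}

We can now formulate the main estimate. All functions in it are real.

\begin{theorem}\label{est}
Let $|I|\le1$ and let $t_0$ be an endpoint of $I$. Then
\begin{equation}\label{lin}
\|u\|_{L^4L^{12}}\ls\|u\|_\X\ls\|(u,\p u)(t_0)\|_2+\|Pu\|_\N .
\end{equation}
Suppose that $\mu_0\le\mu_1\le\mu_2\le\la$, and that $\|a\|_{\A_\la}$, $\|u_1\|_{(\mu_1)}$, $\|u_2\|_{(\mu_2)}$ and $\|w\|_{(\la)}$ are at most $1$. Then
\begin{equation}\label{tri}
\|a\,u_2\,Q(u_1,w)\|_{[\la]}+\|a\,w\,Q(u_1,u_2)\|_{[\la]}\ls(\mu_1/\mu_2)^{1/20}.
\end{equation}
If also $\|a\|_{L^4L^\infty}\le\mu_3^{-1/4}$ and $\|a\|_{L^4L^{12}}\le\mu_3^{-1/2}$, where $\mu_2\le\mu_3\le\la$, then
\begin{equation}\label{tri2}
\|a\,w\,Q(u_1,u_2)\|_{[\la]}\ls(\mu_1/\mu_3)^{1/20}.
\end{equation}
\end{theorem}

By Gronwall's inequality, the right side of \eqref{lin} may have $P$ replaced by any operator that differs from it by first order terms with bounded coefficients.

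\section{Energy flux in angular sectors}

The linear theory rests on the following statement.

\begin{proposition}\label{half}
Operators of class $\mathcal O_\la$ are bounded on $S_\la$, and hence on $N_\la$. If $(\p_t+iH)v=f\in L^1L^2$ on $I$ and $t_0$ is an endpoint of $I$, then
\[
\|v\|_{S_\la}\ls\|v(t_0)\|_2+\|f\|_{N_\la}.
\]
\end{proposition}

We first explain what this gives for $P$. For real $u$ with spectrum in $\An^2_\la$ put
\[
\|u\|_{X_\la}=\|u\|_{L^\infty L^2}+\la^{-1}\|\p_tu\|_{L^\infty L^2}+\la^{-1}\|Pu\|_{N_\la}+\la^{-3/2}\|Pu\|_{L^2L^2},
\]
and let $U=u+iB\p_tu$, which has spectrum in $\An^3_\la$. By \eqref{calc}, $(\p_t+iH)U$ equals $iBPu$ up to an error whose $L^2$ norm at each time is $O(\|u\|_2+\la^{-1}\|\p_tu\|_2)$. Therefore
\begin{equation}\label{U}
u=\re U,\qquad\|U\|_{S_\la}+\|\p_tu-\re(-iHU)\|_{L^\infty L^2}\ls\|u\|_{X_\la}.
\end{equation}

The commutator of a Lipschitz function with a multiplier of order one is bounded on $L^2$ \cite{CM}. Applying this to $\sum\pm\p_i\Delta_\la$ and averaging over signs gives $\sum\|[P,\Delta_\la]u\|_2^2\ls\|\nabla u\|_2^2$. Also, smooth multipliers at frequency $\la$ are bounded on $X_\la$. It follows that, with $\Lambda(s)=\min(s,1/s)^{1/2}$,
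\begin{equation}\label{dyadic}
\sum_\la\la^2\|\Delta_\la u\|_{X_\la}^2\ls\|u\|_\X^2,\qquad
\|\Delta_\la u\|_{X_\la}\ls\la^{-3/2}\Lambda(\la/\mu)\|u\|_{(\mu)}.
\end{equation}

For large $\la$, the half-wave $U$ of $\Delta_\la u$ satisfies $\la\|U(t)\|_2\approx\|\p\Delta_\la u(t)\|_2$. We apply Proposition \ref{half} to it between $t_0$ and $t$, and use the ordinary energy inequality for the remaining $\la$. Summing squares and using Gronwall's inequality, we obtain the second inequality in \eqref{lin}.

To prove Proposition \ref{half} we need a commutator bound and two lemmas. If $c$ is Lipschitz and the $m_\ka$ are multipliers adapted to the sectors, then
\begin{equation}\label{comm}
\sum_\ka\|[c,m_\ka]v\|_2^2\ls(\theta\la)^{-2}\|v\|_2^2,\qquad
\sum_\ka\|[H,m_\ka]v\|_2^2\ls\theta^{-2}\|v\|_2^2 .
\end{equation}
Indeed, the part of $c$ with frequencies above $\theta\la$ is $O((\theta\la)^{-1})$ in $L^\infty$. For the rest of $c$, each commutator has norm $O((\theta\la)^{-1})$ and sees only $O(1)$ sectors of $v$. The second bound follows from the first.

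In the next lemma a superscript $y$ denotes translation by $y$ in $x$.

\begin{lemma}\label{escape}
Let $W\in\W_\ka(C_0)$. There are functions $\Psi$ and $w$ on $J\times\R^3$, with $0\le\Psi\le1$ and $|\nabla\Psi|\le w\ls\theta\la$, having the following property. If $v$ has spectrum in the support of $\tilde\Pi_\ka$, if $(\p_t+iH)v=f$, and if $|y|\le\theta$, then
\[
\iint(W^y+\theta w^y)|v|^2\ls\sum_{t\in\p J}\|v(t)\|_2^2+\int_J\|v\|_2^2\,dt+\Bigl|\int_J\langle f,\Psi^yv\rangle\,dt\Bigr|.
\]
\end{lemma}

By a \emph{source at $(\theta,J)$} we mean a function
\[
G=\sum_\ka\Pi_\ka(W_\ka h_\ka),\qquad W_\ka\in\W_\ka(2C_0),\qquad\sum_\ka\iint W_\ka|h_\ka|^2\le1 .
\]
Then $\Fl_{\theta,J}(v)=\sup_G|\int\langle G,v\rangle dt|$, and $\|G\|_{L^2L^2}\ls\theta\la^{1/2}$.

\begin{lemma}\label{source}
Let $G$ be a source at $(\theta,J)$. If $(\p_t+iH)v=G$ on $\R$ and $\|v(t_0)\|_2\le1$ for some $t_0$, then $\Fl_{\theta',J'}(v)\ls1$ for all $\theta'\ge\theta$ and all $J'$.
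\end{lemma}

\noindent{\bf Proof of Proposition \ref{half}.}
Let $T$ be multiplication by a bounded Lipschitz function, or a multiplier $m(D/\la)$. Since $[H,T]=O(1)$, the operator $e^{itH}Te^{-itH}$ is Lipschitz in $t$, so $T$ is bounded on $V^2$. By \eqref{temp}, $T$ is bounded on $L^2(W)$. The commutators $[T,\Pi_\ka]$ are controlled by \eqref{comm} and $W\le\theta^2\la$. This proves the first assertion.

Lemma \ref{source} with $G=0$ handles the free wave, so assume $v(t_0)=0$. It also shows that step functions $z=\sum1_{[t_j,t_{j+1})}e^{-itH}z_j$ satisfy $\|z\|_{S_\la}^2\ls\sum\|z_j\|_2^2$, because $\Fl^2$ is subadditive over disjoint time intervals. By Duhamel's formula, $\|v\|_{V^2}$ is controlled by the pairings of $f$ with such step functions. Hence
\begin{equation}\label{v2}
\|v\|_{V^2}\ls\|f\|_{N_\la}.
\end{equation}

Next let $G$ be a source at $(\theta,J)$ supported in $I$. Let $z$ solve $(\p_t+iH)z=G$ and vanish at the other endpoint of $I$. Then $|\int\langle G,v\rangle|=|\int\langle f,z\rangle|$, so it suffices to show that $\|z\|_{S_\la}\ls1$. Since $\|G\|_{N_\la}\le1$, \eqref{v2} bounds $\|z\|_{V^2}$. Lemma \ref{source} bounds the fluxes of $z$ with $\theta'\ge\theta$. If $\theta'<\theta$, take a source $G'$ at $(\theta',J')$ supported in $I$, and let $v'$ be the corresponding solution with $v'(t_0)=0$. Then
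\[
\Bigl|\int\langle G',z\rangle\,dt\Bigr|=\Bigl|\int\langle G,v'\rangle\,dt\Bigr|\le\Fl_{\theta,J}(v')\ls1,
\]
by Lemma \ref{source} with the two angles interchanged. \qed

\medskip
\noindent{\bf Proof of Lemma \ref{escape}.}
Let $t_0$ be the left endpoint of $J$ and set
\[
\Psi_0(t,x)=\sup\int_{t_0}^tW(s,\Gamma(s))\,ds,
\]
the supremum being over $(\ka,C_0)$-curves with $\Gamma(t)=x$. Then $0\le\Psi_0\le1$. If we move $x$ by $y$ and keep the control $\Gamma'-V(\Gamma,\ka)$ fixed, the whole curve moves by $O(|y|)$. So \eqref{temp} gives $|\nabla\Psi_0|\ls\theta\la$. As $W$ is bounded, $\Psi_0$ is Lipschitz in $t$ as well. Prolonging curves with an arbitrary constant control, we find that almost everywhere
\[
\p_t\Psi_0+V(x,\ka)\cdot\nabla\Psi_0\ge W+C_0\theta|\nabla\Psi_0|.
\]
Let $k(y)=c(\theta\la)^3(1+\theta\la|y|)^{-5}$ have integral one, and put $\Psi=k*\Psi_0$ and $w=k*|\nabla\Psi_0|$. We have $k*W\gtrsim W$, and commuting $V$ with the convolution costs $O(1)$. Therefore, for $|y|\le\theta$,
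\begin{equation}\label{mono}
\p_t\Psi^y+V(x,\ka)\cdot\nabla\Psi^y\ge cW^y+(C_0-C)\theta w^y-C,
\end{equation}
with $C$ independent of $C_0$.

The kernel of $H$ is $H(x,x')=\frac12(K(x,x-x')+K(x',x-x'))$, where $|K|+|\nabla_xK|\ls\la^4(1+\la|h|)^{-N}$ at $(x,h)$ for all $N$. Writing $\Psi(x)-\Psi(x')$ as an integral along a segment, we get $\langle i[H,\Psi]v,v\rangle=\int\nabla\Psi\cdot j\,dz$, where
\[
j(z)=-i\int_0^1\!\!\int h\,H(z+(1-s)h,z-sh)\,v(z-sh)\,\bar v(z+(1-s)h)\,dh\,ds.
\]
Replacing the kernel here by $K(z,h)$ costs $O(\la^{-1})$ times an average of $|v|^2$ at scale $\la^{-1}$. What remains is the sesquilinear multiplier with symbol $\int_0^1V(z,s\xi+(1-s)\eta)\,ds$. On the sector this symbol is $V(z,\ka)$ plus $\theta$ times an adapted symbol. Since $w(x+y)\le(1+\theta\la|y|)^5w(x)$, we conclude that
\[
\langle i[H,\Psi^y]v,v\rangle\ge\int\bigl(V(x,\ka)\cdot\nabla\Psi^y-C\theta w^y\bigr)|v|^2\,dx,
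\]
again with $C$ independent of $C_0$. Take $C_0$ large, combine this with \eqref{mono}, and integrate $\frac d{dt}\langle\Psi^yv,v\rangle$ over $J$. \qed

\medskip
\noindent{\bf Proof of Lemma \ref{source}.}
We begin at the angle $\theta$ itself. Let
\[
E=\sup_t\|v(t)\|_2,\qquad\Phi^2=\sum_\ka\sup_{W\in\W_\ka(C_0)}\iint W|\tilde\Pi_\ka v|^2<\infty .
\]
If $C_0$ is large, then $\W_{\ka_1}(2C_0)\subset\W_\ka(C_0)$ whenever $\tilde\Pi_\ka\Pi_{\ka_1}\ne0$. The sector multipliers are bounded on $L^2(W_{\ka_1})$ by \eqref{temp}. So the Schwarz inequality gives
\[
\int|\langle G,v\rangle|\,dt+\sum_\ka\Bigl|\int\langle\tilde\Pi_\ka G,\Psi_\ka\tilde\Pi_\ka v\rangle\,dt\Bigr|\ls\Phi
\]
whenever $|\Psi_\ka|\le1$. Thus $E^2\ls1+\Phi$. Apply Lemma \ref{escape} to each $\tilde\Pi_\ka v$ and sum. By \eqref{comm} the commutators contribute $O(|J|\theta^{-1}E^2)$, and so $\Phi^2\ls E^2+\Phi$. Hence $E+\Phi\ls1$.

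Now let $\theta'\ge\theta$, and choose weights $W_{\ka'}$ at $(\theta',J')$. Let $\Psi_{\ka'}$ and $w_{\ka'}$ be given by Lemma \ref{escape}, and put
\[
v_{\ka'}=\Pi_{\ka'}v,\qquad Z(y)^2=\sum_{\ka'}\theta'\iint w_{\ka'}^y|v_{\ka'}|^2 .
\]
Split $\Psi^y_{\ka'}=\Psi^\flat_{\ka'}+\Psi^\sharp_{\ka'}$, where $\Psi^\flat_{\ka'}$ is a mollification with spectrum in $|\xi|\le c\theta\la$. When $\Psi^\flat_{\ka'}v_{\ka'}$ is paired with the term $\ka$ of $G$, we may replace $v$ by $\tilde\Pi_\ka v$. Each $\ka$ meets $O(1)$ sectors $\ka'$, so these pairings total $O(\Phi)$.

For the other part we have
\[
|\Psi^\sharp_{\ka'}|^2\ls|\Psi^\sharp_{\ka'}|\ls(\theta\la)^{-1}\int w_{\ka'}^{y+y'}\,d\nu(y'),
\]
where $\nu\ge0$ and $\int(1+\theta\la|y'|)^3d\nu\ls1$. Since $\|G\|^2_{L^2L^2}\ls\theta\theta'\la$, Lemma \ref{escape} yields, for $|y|\le\theta'$,
\begin{equation}\label{Z}
Z(y)^2+\sum_{\ka'}\iint W_{\ka'}^y|v_{\ka'}|^2\ls1+\Bigl(\int Z(y+y')^2d\nu(y')\Bigr)^{1/2}.
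\end{equation}
If $|y|>\theta'$ we simply use $Z(y)^2\ls\la\le(\theta\la|y|)^3$. Thus $Z_*^2=\sup_y(1+\theta\la|y|)^{-3}Z(y)^2$ is finite and satisfies $Z_*^2\ls1+Z_*$. So $Z_*\ls1$, and \eqref{Z} with $y=0$ finishes the proof. \qed

\section{Products of half-waves}

Let $m\le M$ be dyadic. Let $U\in S_m$ and $U'\in S_M$ have norms at most $1$ and spectra in $\An^4_m$ and $\An^4_M$. Let $Y$ be $UU'$ or $U\overline{U'}$.

Let $\theta_*$ be the least dyadic number with $\theta_*\ge m^{-1/3}$. We decompose $Y=\sum_{\theta_*\le\theta\le\theta_0}Y_\theta$ by a smooth partition of unity in the distance $\delta$ between the directions of the frequencies of $U$ and $U'$. On the piece $Y_\theta$ we arrange that $\delta\ge2C_1\theta$ unless $\theta=\theta_*$, and that $\delta\le8C_1\theta$ unless $\theta=\theta_0$. If $\theta_*>\theta_0$, so that $m\ls1$, we keep $Y$ as a single piece $Y_{\theta_0}$; the bounds for it below then follow at once from Bernstein's inequality.

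After expanding in Fourier series on each pair of boxes, $Y_\theta$ is a rapidly convergent sum of expressions
\begin{equation}\label{whit}
\sum_{\ka\sim\ka'}(m_\ka\Pi_\ka U)(m_{\ka'}\Pi_{\ka'}U'),
\end{equation}
with adapted multipliers, and with the second factor conjugated if necessary. Each sector occurs in $O(1)$ pairs. We have $|\ka-\ka'|\ls\theta$, and $|\ka-\ka'|\ge C_1\theta$ unless $\theta=\theta_*$. The first factor in \eqref{whit} is dominated by $U_\ka^\sharp=(k_\ka*|\Pi_\ka U|^2)^{1/2}$, and similarly for the second.

We shall sometimes need only the part of $Y$ with frequencies below some $n\le m$. For this purpose let $K=n^3(1+n|x|)^{-10}$ if $1\le n<m$, and let $K$ be the Dirac mass if $n=m$.

\begin{lemma}\label{bil}
Suppose that $\gamma=\theta m/n\ls1$, and let $\sigma(t)=\sum_{\ka\sim\ka'}\|K*(U^\sharp_\ka U'^\sharp_{\ka'})(t)\|_2$. Then
\begin{equation}\label{bil1}
\sigma(t)\ls\gamma n^{3/2}\|U(t)\|_2\|U'(t)\|_2,\qquad\|\sigma\|_{L^2_t}\ls m\gamma^{-1/2}.
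\end{equation}
\end{lemma}

Before proving this we record two consequences. Take $n=m=M=\la$ and $U=U'=\Delta^3_\la e^{-itH}f$ with $\|f\|_2=1$. Each term of \eqref{whit} has spectrum in a box of volume $O(\theta^2\la^3)$, so $\|Y_\theta\|_{L^2L^6}\ls\la^2\theta^{1/6}$. Summing gives $\|U\|_{L^4L^{12}}\ls\la$. An $L^4_t$ bound for free waves extends to $V^2$, by the embedding $V^2\subset U^4$ of \cite{KT}, \cite{HHK}. With Bernstein's inequality we get
\begin{equation}\label{str}
\|\Delta^3_\la U\|_{L^4L^{12}}\ls\la\|U\|_{V^2},\qquad\|\Delta^3_\la U\|_{L^4L^\infty}\ls\la^{5/4}\|U\|_{V^2}.
\end{equation}
In view of \eqref{U}, \eqref{dyadic} and the Littlewood--Paley inequality, this completes the proof of \eqref{lin}.

The second consequence concerns waves that have been smoothed in time. Fix $\varphi$ with $\hat\varphi\in C_0^\infty(\R)$ and $\int\varphi=1$. If $\|U\|_{S_\la}\le1$, the spectrum of $U$ lies in $\An^3_\la$, and $d\ge1$, let
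\[
U^d(t)=\Delta^3_\la\int\varphi(s)\,e^{-isH/d}\,U(t-s/d)\,ds .
\]
A function of bounded $2$-variation differs from its translate by $s$ by $O(|s|^{1/2})$ in $L^2_t$. Together with \eqref{calc} this gives
\begin{equation}\label{trunc}
\begin{gathered}
\|U-U^d\|_{L^2L^2}\ls d^{-1/2},\qquad\|(\p_t+iH)U^d\|_{L^2L^2}\ls d^{1/2},\\
\|PU^d\|_{L^2L^2}\ls(\la+d)d^{1/2}.
\end{gathered}
\end{equation}
Also, $U^d$ is bounded in $L^\infty L^2\cap L^1L^2$, it obeys the bounds in \eqref{str}, and its space-time frequencies are $O(\la+d)$.

We shall apply Bernstein's inequality to functions such as $Pu$, which are not quite band-limited. Suppose that $u$ has spectrum in a box inside $|\xi|\ls\la$ whose shortest side is $r$. Mollifying the coefficients at scale $1/r$ changes $Pu$ and $\rho(x,D)u$ pointwise by $O(\la^2/r)$ and $O(\la/r)$, respectively, times an average of $|u|$ adapted to the dual box. The mollified expressions have spectrum in a comparable box. So Bernstein's inequality holds once we add $\la^2r^{-1}\|u\|_2$, or $\la r^{-1}\|u\|_2$, to the $L^2$ norm. In every application the added term obeys the same bound as the main term.

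\begin{lemma}\label{bil2}
Let $U,U'$ have spectra in $\An^3_m$, $\An^3_M$. Let $d\ge n$ and $\gamma=\theta m/n\ls1$, and form $Y_\theta$ from $U^d$ and $U'^d$. Then
\begin{gather*}
\|K*|Y_\theta|\|_{L^\infty L^2}\ls\gamma n^{3/2},\qquad\|K*|Y_\theta|\|_{L^2L^2}\ls m\gamma^{-1/2},\\
\|K*|PY_\theta|\|_{L^2L^2}\ls\gamma n^{3/2}d^{1/2}(M+d).
\end{gather*}
\end{lemma}

\noindent{\bf Proof.}
By \eqref{bil1} and \eqref{trunc}, passing to $U^d$ and $U'^d$ changes $\sigma$ by $O(\gamma n^{3/2}d^{-1/2})$ in $L^2_t$. So the bounds \eqref{bil1} persist, which gives the first two estimates.

For the third, apply \eqref{leib} to a term $u_\ka u'_{\ka'}$ of \eqref{whit}. Write $\p_tu_\ka=-i\rho(x,D)u_\ka+f_\ka$. We have $\theta^{-2}\le m^{2/3}\le\theta m\ls d$, so \eqref{comm} and \eqref{trunc} give
\[
\sum_\ka\|f_\ka\|_{L^2L^2}^2\ls d,\qquad\sum_\ka\|Pu_\ka\|_{L^2L^2}^2\ls(M+d)^2d,
\]
and the same holds for $u'_{\ka'}$. In every term containing one of these functions we use the inequality $K*|h|^2\ls\gamma^2n^3\|h\|_2^2$ for the factor $h$ at frequency $m$; see \eqref{point} below. These terms then satisfy the required bound.

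The remaining term has the bilinear symbol $\pm2(\rho(x,\xi)\rho(x,\eta)-g^{ij}\xi_i\eta_j)$. This vanishes to second order when $\xi$ and $\eta$ have the same direction, so it is $\theta^2mM$ times an adapted symbol. Its contribution is $O(\theta^2mM\cdot m\gamma^{-1/2})=O(\gamma^{3/2}n^2M)$, which is acceptable. \qed

\medskip
\noindent{\bf Proof of Lemma \ref{bil}.}
Set
\[
W_\ka(t,x)=\theta^2m\int(1+\theta m|x-y|)^{-4}|\Pi_\ka U(t,y)|^2\,dy .
\]
Since $\theta m\ls n\le m$, we have $K*k_\ka\ls n(\theta m)^2(1+\theta m|x|)^{-4}$, and therefore
\begin{equation}\label{point}
K*(U_\ka^\sharp)^2\ls nm\,W_\ka\le\gamma^2n^3\|\Pi_\ka U(t)\|_2^2 .
\end{equation}
By the Schwarz inequality, and because $W_\ka$ varies slowly at scale $(\theta m)^{-1}$,
\begin{equation}\label{pair}
\|K*(U_\ka^\sharp U'^\sharp_{\ka'})\|_2^2\ls nm\int W_\ka|\Pi_{\ka'}U'|^2\,dx .
\end{equation}
This gives the first bound in \eqref{bil1}, and that implies the second when $\theta=\theta_*$. For $\theta>\theta_*$ it suffices to prove that
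\begin{equation}\label{onJ}
\|\sigma\|_{L^2(J)}^2\ls nm\qquad\text{if }|J|=\theta,
\end{equation}
because $I$ is covered by $O(\theta^{-1})$ such intervals and $nm/\theta=m^2/\gamma$. Let $F_\ka$ be the term $\ka$ in the sum defining $\Fl_{\theta,J}(U)^2$.

We claim that $\int_JW_\ka(t,\Gamma(t))\,dt\ls F_\ka$ for every $(\ka',2C_0)$-curve $\Gamma$. This integral equals $\iint Z|\Pi_\ka U|^2$ with $Z=\theta^2m(1+\theta m|x-\Gamma(t)|)^{-4}$. So we must check that $Z$ has bounded integral along any $(\ka,2C_0)$-curve $\tilde\Gamma$. If the two curves stay at distance at least $\theta$, this holds because $\theta^2m\ge1$. Otherwise both lie within $O(\theta)$ of some point $x_0$, and
\[
\tilde\Gamma'-\Gamma'=V(x_0,\ka)-V(x_0,\ka')+O(C_0\theta).
\]
The constant vector on the right has length $\gtrsim C_1\theta$. If $C_1$ is large, one component of $\tilde\Gamma-\Gamma$ is therefore monotone with speed at least $\theta$, and the claim follows.

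Put $f_\ka(t)=\|\Pi_\ka U(t)\|_2$, and let $E_\ka\subset J$ be the set where $f_\ka^2>4F_\ka$. By the claim, $1_{J\setminus E_\ka}W_\ka$ is $O(F_\ka)$ times a weight in the class $\W_{\ka'}(2C_0)$ at frequency $M$. By \eqref{pair} and the Schwarz inequality in $\ka$, the times outside $E_\ka$ contribute $O(nm\Fl_{\theta,J}(U)^2\Fl_{\theta,J}(U')^2)$ to \eqref{onJ}.

To treat $E_\ka$, divide $J$ into intervals of length $\ell=(\theta^2m)^{-1}$. The indicator of any one of them, times $\ell^{-1}$, belongs to $\W_\ka(2C_0)$. So the mean $\bar f_\ka$ of $f_\ka$ over that interval is at most $F_\ka^{1/2}$, and $f_\ka\le2|f_\ka-\bar f_\ka|$ on $E_\ka$. By \eqref{comm} and the $V^2$ bound, the $\ell^2$-valued function $(f_\ka)_\ka$ has $2$-variation $O(1)$ on $J$. Hence $\sum_\ka\int_{E_\ka}f_\ka^2\,dt\ls\ell$. By \eqref{point}, these times contribute $O(\gamma^2n^3\ell)=O(nm)$. \qed

\section{Interaction of four waves}

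If $\|a\|_{\A_\la}\le1$ and $a$ is extended by zero outside $I$, then
\begin{equation}\label{mod}
|a|\le1,\qquad\|a(\cdot+z)-a\|_{L^4L^\infty}\ls|z|^{1/4},\quad z\in\R^{1+3}.
\end{equation}
To see this, take $\nu=1/|z|$ in \eqref{approx} and compare $a_\nu$ with its means over balls of radius $|z|$, using Morrey's inequality. Times within $|z|$ of $\p I$ contribute $O(|z|^{1/4})$. In this section we use only \eqref{mod}.

Let $\la_1,\dots,\la_4$ be dyadic, and let $\ell_3\le\ell_4$ be the two largest. Put
\begin{gather*}
m=\min(\la_1,\la_4),\quad M=\max(\la_1,\la_4),\quad m'=\min(\la_2,\la_3),\quad M'=\max(\la_2,\la_3),\\
n=\min(m,M'),\qquad d=\max(n,m').
\end{gather*}

\begin{proposition}\label{four}
Let $|I|\le1$. For $j=1,4$ let $u_j=\re U_j$, where $\|U_j\|_{S_{\la_j}}\le1$ and $U_j$ has spectrum in $\An^3_{\la_j}$. For $j=2,3$ let $u_j$ be real, with $\|u_j\|_{X_{\la_j}}\le1$ and spectrum in $\An^1_{\la_j}$. If $a$ satisfies \eqref{mod}, then
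\begin{equation}\label{quad}
\Bigl|\iint_{I\times\R^3}a\,u_1u_4\,Q(u_2,u_3)\Bigr|\ls mM'\,m'^{8/5}n^{1/10}d^{3/10}\,(\ell_3/\ell_4)^{1/4}.
\end{equation}
\end{proposition}

The product $u_1u_4$ is too large in $L^2$ when its factors are nearly parallel, but then $P(u_1u_4)$ is small. We exploit this by writing $Q(u_2,u_3)$ as $\frac12P(u_2u_3)$ plus an error and integrating by parts.

\medskip
\noindent{\bf Proof of Proposition \ref{four}.}
Assume that $\la_2\le\la_3$, and note that
\begin{equation}\label{triv}
m'^2(n/d)^{1/4}\le m'^{7/4}n^{1/4}\le m'^{8/5}n^{1/10}d^{3/10}.
\end{equation}
Extend $Y=u_1u_4$ by zero outside $I$. Extend $u_2$ and $u_3$ by solving $Pu=0$, then apply $\Delta^2_{\la_j}$ and a smooth cutoff in time. They are then supported in an interval of length $3$, and their norms are still $O(1)$. Let $U_2,U_3$ be as in \eqref{U}, and let $G=Q(u_2,u_3)$. By \eqref{str},
\begin{equation}\label{Y}
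\|Y\|_{L^4L^2}\ls m^{5/4},\qquad\|Y\|_{L^4L^{12/7}}\ls m .
\end{equation}

\emph{Step 1: the null form.}
For $j=2,3$ put $u_j^<=\re U_j^{m'}$ and $u_j^>=u_j-u_j^<$. By \eqref{U} and \eqref{trunc}, we have the following bounds in $L^2L^2$:
\[
\|u_j^>\|\ls m'^{-1/2},\quad\|\p u_j^>\|\ls\la_jm'^{-1/2},\quad\|Pu_j^<\|\ls\la_jm'^{1/2},\quad\|Pu_2\|+\|Pu_2^>\|\ls m'^{3/2}.
\]
Let $X=u_2u_3^<$. By \eqref{leib},
\[
G=\tfrac12PX+E,\qquad E=Q(u_2,u_3^>)-\tfrac12u_2Pu_3^<-\tfrac12u_3^<Pu_2 .
\]
We can write $X=\sum X_\beta$, over dyadic $\beta\le1$, with
\begin{equation}\label{X}
\|X_\beta\|_{L^2L^2}\ls m'\beta^{-1/2},\qquad\|PX_\beta\|_{L^2L^2}\ls\beta m'^2M' .
\end{equation}
For $u_2^<u_3^<$ this is Lemma \ref{bil2}. The product $u_2^>u_3^<$ satisfies \eqref{X} with $\beta=1$, by \eqref{leib} and Bernstein's inequality for the first factor. In the same way $\|E\|_{L^2L^2}\ls m'^2M'$.

We also estimate $E$ in $L^{4/3}L^2$. In its first two terms we put the factor involving $u_2$ in $L^4L^\infty$. In the third we put $u_3^<$ in $L^4L^{12}$ and $Pu_2$ in $L^2L^{12/5}$. Altogether,
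\begin{equation}\label{G}
\|G\|_{L^2L^2}+\|PX\|_{L^2L^2}\ls m'^2M',\qquad\|E\|_{L^{4/3}L^2}\ls m'^{7/4}M' .
\end{equation}
Mollifying $g$ at scale $1/r$ changes $G$ by $O(r^{-1}m'^{9/4}M')$ in $L^4L^2$, and by $M'^{1/4}$ times this in $L^4L^{12/5}$. Taking $r=M'$ and using Bernstein's inequality, applied in the case of $E$ to the factors involving $u_3$, we also obtain
\begin{equation}\label{G2}
\|G\|_{L^2L^{12/5}}\ls m'^2M'^{5/4},\qquad\|E\|_{L^{4/3}L^{12/5}}\ls m'^{7/4}M'^{5/4}.
\end{equation}

\emph{Step 2: the case $\ell_3\ll\ell_4$.}
The integral vanishes if $a$ and $g$ are both truncated to frequencies below $c\ell_4$. These truncations cost $O(\ell_4^{-1/4})$ in $L^4L^\infty$ and $O(\ell_4^{-1})$ in $L^\infty$, respectively. By \eqref{Y} and \eqref{G} the integral is therefore $O(\ell_4^{-1/4}m^{5/4}m'^2M')$. Since $mm'\le n\ell_3$, \eqref{quad} follows from \eqref{triv}.

\emph{Step 3: decomposition of $Y$.}
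From now on $\ell_3\approx\ell_4$. We claim that, up to an error $O(mM'm'^{7/4}n^{1/4})$, the integral equals $\frac12\iint\tilde aZ\,PX$. Here $\tilde a$ satisfies \eqref{mod} up to a constant, and $Z=Z^\flat+\sum Z_\gamma$, over dyadic $\gamma\ls1$, with
\begin{equation}\label{Zs}
\begin{gathered}
\|Z^\flat\|_{L^2L^2}\ls m(n/d)^{1/2},\qquad\|Z_\gamma\|_{L^2L^2}\ls m\gamma^{-1/2},\\
\|PZ_\gamma\|_{L^2L^2}\ls\gamma mM'(nd)^{1/2},\\
\|Z_\gamma\|_{L^4L^2}+M'^{-1}\|\p Z_\gamma\|_{L^4L^2}\ls mn^{1/4}\gamma^{1/4}.
\end{gathered}
\end{equation}

Suppose first that $M\ls M'$, so that $n\approx m$. The term $\iint aYE$ is acceptable by \eqref{Y} and \eqref{G}, and we take $\tilde a=a$ and $Z=Y$. We apply Lemma \ref{bil2} with $K$ the Dirac mass and with smoothing parameter $\max(m,m')\approx d$. The resulting pieces are the $Z_\gamma$, and $Z^\flat$ is the error caused by smoothing. The $L^4L^2$ bound follows by interpolation, and the space-time frequencies of $Z_\gamma$ are $O(M')$. This gives \eqref{Zs}.

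The other possibility is that $m\approx M\gg M'$, so that $n=d=M'$. Let $\tilde a$ be the truncation of $a$ to spatial frequencies below $M'$. The terms $\iint(a-\tilde a)YG$ and $\iint\tilde aYE$ are acceptable by \eqref{Y} and \eqref{G2}. Let $\pi$ be a smooth truncation to $|\xi|\ls k$, where $k$ is a large dyadic multiple of $M'$, and put $Z=\pi Y$. In $\iint\tilde a(Y-Z)PX$ only the part of $g$ with frequencies above $M'$ contributes. Its contribution to $PX$ is $O(|\nabla X|+M'^{-1}|\nabla^2X|)$, whose $L^{4/3}L^{12/5}$ norm is $O(m'^{5/4}M'^{5/4})$. So this term is acceptable as well.

Now $2Y=\re(U_1U_4+U_1\overline{U_4})$. Of the first product, only the piece $\theta=\theta_0$ survives $\pi$. It is $O(m)$ in $L^2L^2$ by Lemma \ref{bil}, and we include it in $Z^\flat$. If $k^3\le m^2$ we include the second product too, since $\|\pi(U_1\overline{U_4})\|_{L^2L^2}\ls k^{3/2}$. Otherwise we replace $U_j$ by $U_j^k$, which adds $O(k)$ to $Z^\flat$. Only the pieces $Y_\theta$ with $\gamma=\theta m/k\ls1$ then survive $\pi$, and we set $Z_\gamma=\frac12\re\pi Y_\theta$.

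Apply Lemma \ref{bil2} with both of its parameters $n$ and $d$ equal to $k$. Since $g$ is Lipschitz, we have $|[P,\pi]Y_\theta|\ls k\,K*|Y_\theta|$. This is acceptable in \eqref{Zs}, because $\gamma\ge m^{2/3}/k$ gives $k\gamma^{3/2}\ge1$. Finally, any $z$ with spectrum in $|\xi|\ls k$ satisfies
\[
\|\p_tz\|_{L^4L^2}\ls k\|z\|_{L^4L^2}+k^{-3/4}\|Pz\|_{L^2L^2},
\]
by Taylor's formula on time intervals of length $1/k$. Thus \eqref{Zs} holds in this case too.

\emph{Step 4: integration by parts.}
Let $a_\gamma$ be the space-time mollification of $\tilde a$ at scale $1/s$, where $s=d\gamma^{3/4}\ls M'$. By \eqref{mod},
\[
\|\tilde a-a_\gamma\|_{L^4L^\infty}\ls s^{-1/4},\qquad\|\p^ja_\gamma\|_{L^4L^\infty}\ls s^{j-1/4},\quad j=1,2 .
\]
Together with \eqref{leib} and \eqref{Zs} this gives
\[
\|(\tilde a-a_\gamma)Z_\gamma\|_{L^2L^2}\ls m(n/d)^{1/4}\gamma^{1/16},\qquad
\|P(a_\gamma Z_\gamma)\|_{L^2L^2}\ls\gamma^{13/16}mM'n^{1/4}d^{3/4}.
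\]
So $\tilde aZ^\flat$ and $\sum(\tilde a-a_\gamma)Z_\gamma$ can be paired directly with $PX$, by \eqref{G} and \eqref{triv}. In the remaining terms $P$ may be placed on either factor, and hence
\[
\Bigl|\iint a_\gamma Z_\gamma\,PX_\beta\Bigr|\ls mM'\min\bigl(\beta\gamma^{-1/2}m'^2,\ \beta^{-1/2}\gamma^{13/16}m'n^{1/4}d^{3/4}\bigr).
\]
The geometric mean of the two entries, with weights $3/5$ and $2/5$, is
\[
\beta^{2/5}\gamma^{1/40}\,m'^{8/5}n^{1/10}d^{3/10}.
\]
Summing over $\beta$ and $\gamma$ proves \eqref{quad}. \qed

\section{End of Proof of Theorem \ref{est}: Summation over Frequencies}

By \eqref{lin} and the Sobolev and Gagliardo--Nirenberg inequalities, $\|u\|_{(\mu)}\le1$ implies
\begin{equation}\label{basic}
\begin{gathered}
\|u\|_{L^4L^{12}\cap L^\infty L^6}+\|\p u\|_{L^\infty L^2}\ls\mu^{-1/2},\\
\|\p u\|_{L^4L^{12}\cap L^\infty L^6}+\|\p^2u\|_{L^\infty L^2}\ls\mu^{1/2},\\
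\|u\|_{L^4L^\infty}\ls\mu^{-1/4},\qquad\|u\|_{L^\infty L^\infty}+\|\p u\|_{L^\infty L^3}\ls1 .
\end{gathered}
\end{equation}
We shall deduce \eqref{tri} and \eqref{tri2} from three estimates at the level of the energy.

\begin{lemma}\label{three}
Let $\mu,\mu'\ge\mu_0$, $\|u\|_{(\mu)}\le1$ and $\|u'\|_{(\mu')}\le1$, and let $a$ satisfy \eqref{mod}. Then
\begin{align}
\|a\,u\,Q(u',z)\|_{\N^+}&\ls\bigl((\mu'/\mu)^{1/20}+(\mu'/\mu)^{1/2}\bigr)\|z\|_\X,\label{T1}\\
\|a\,z\,Q(u',u)\|_{\N^+}&\ls(\mu'/\mu)^{1/20}\|z\|_\X\qquad\text{if }\mu'\le\mu,\label{T2}\\
\|b\,z\,Q(u',u)\|_{\N^+}&\ls\bigl(\mu'^{1/4}\|b\|_{L^4L^\infty}+\mu'^{1/2}\|b\|_{L^4L^{12}}\bigr)\|z\|_{L^4L^{12}\cap L^\infty L^6}.\label{T3}
\end{align}
\end{lemma}

Granting this, let $F_1=au_2Q(u_1,w)$ and $F_2=awQ(u_1,u_2)$. By \eqref{basic} these are $O(\mu_1^{1/2})$ in $L^\infty L^2$, and so are the terms of $\p F_j$ in which $g$ is differentiated. This contributes $(\mu_1/\la)^{1/2}$ to $\|F_j\|_{[\la]}$.

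The functions $F_1$ and $F_2$ themselves, and the terms in which $\p$ falls on $w$, are handled by \eqref{T1} and \eqref{T2}. For \eqref{tri2} we use \eqref{T3} with $b=a$ instead. The other terms are listed below, with their contributions to $\|F_j\|_{[\la]}$.
\[
\begin{array}{lll}
a\,\p u_2\,Q(u_1,w)&\eqref{T2},\ (u,u')=(w,u_1)&(\mu_1/\la)^{1/20}\\
a\,u_2\,Q(\p u_1,w)&\eqref{T1},\ (u,u')=(u_2,w)&(\mu_1/\mu_2)^{1/2}\\
\p a\,u_2\,Q(u_1,w)&\eqref{T3},\ (b,z,u')=(u_2,\p a,u_1)&(\mu_1/\mu_2)^{1/4}\\
a\,w\,Q(u_1,\p u_2)&\eqref{T1},\ (u,u')=(w,u_1)&(\mu_1/\la)^{1/20}\\
a\,w\,Q(\p u_1,u_2)&\eqref{T1},\ (u,u')=(w,u_2)&(\mu_1/\la)^{1/2}\\
\p a\,w\,Q(u_1,u_2)&\eqref{T3},\ (b,z,u')=(w,\p a,u_1)&(\mu_1/\la)^{1/4}
\end{array}
\]
All of these are acceptable, so only the lemma remains.

\medskip
\noindent{\bf Proof of Lemma \ref{three}.}
We first bound the three products in $L^2L^{3/2}\subset L^2H^{-1/2}$. Put $\p u'$ in $L^4L^{12}$. In \eqref{T1} and \eqref{T2}, put the undifferentiated wave in $L^4L^{12}$ and the remaining derivative in $L^\infty L^2$. This gives the factor $(\mu'/\mu)^{1/2}$. In \eqref{T3} use $b\in L^4L^{12}$, $z\in L^\infty L^6$ and $\p u\in L^\infty L^3$.

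By \eqref{G2} and \eqref{dyadic}, $\|Q(u',u)\|_{L^2L^{12/5}}\ls\mu'^{1/4}$. H\"older's inequality then bounds the product in \eqref{T3} in $L^1L^2$, which proves \eqref{T3}.

For the other two estimates we pair with finite sums $\sum\Delta_{\la_4}v_{\la_4}$. The numbers $y_{\la_4}=\|v_{\la_4}\|_{S_{\la_4}}$ are at most $1$, and $\sum_{\la_4>\mu_0}y_{\la_4}^2\le1$. We decompose the other factors dyadically and use \eqref{dyadic} and Proposition \ref{four}. Let $\|z\|_\X=1$, so that $x_\nu=\nu\|\Delta_\nu z\|_{X_\nu}$ is bounded in $\ell^2$.

In \eqref{T1}, let $u,u',z$ have frequencies $\la_1,\la_2,\la_3$, and put $r=\la_2/\la_1$. We have $m'M'=\la_2\la_3$, $n\le\la_1$ and $d\le\max(\la_1,\la_2)$. So the general term is at most a constant times
\[
\Lambda\Bigl(\frac{\la_1}\mu\Bigr)\Lambda\Bigl(\frac{\la_2}{\mu'}\Bigr)(r^{1/10}+r^{2/5})
\min\Bigl(1,\frac{\la_4}{\la_1}\Bigr)\min\Bigl(1,\frac{\la_3}{\la_2}\Bigr)^{3/5}\Bigl(\frac{\ell_3}{\ell_4}\Bigr)^{1/4}x_{\la_3}y_{\la_4}.
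\]
The sequence $\min(1,\la_4/\la_1)^{1/2}y_{\la_4}$ has $\ell^2$ norm $O(1+\log_+(\mu/\la_1))$. The remaining kernel in $(\la_3,\la_4)$ has row and column sums $O(1+|\log r|)$. We apply Schur's test and then sum over $\la_1$ and $\la_2$, which is possible because $2/5<1/2$. The result is
\[
O\Bigl(\bigl((\mu'/\mu)^{1/10}+(\mu'/\mu)^{2/5}\bigr)\bigl(1+|\log(\mu'/\mu)|\bigr)\Bigr),
\]
and \eqref{T1} follows.

In \eqref{T2}, let $z,u',u$ have frequencies $\la_1,\la_2,\la_3$. Since $d\le M'$, the general term is at most a constant times
\[
\Lambda\Bigl(\frac{\la_2}{\mu'}\Bigr)\Lambda\Bigl(\frac{\la_3}\mu\Bigr)\Bigl(\frac{\la_2}{\la_3}\Bigr)^{1/10}
\min\Bigl(1,\frac m{M'}\Bigr)^{1/10}\Bigl(\frac{\ell_3}{\ell_4}\Bigr)^{1/4}x_{\la_1}y_{\la_4}.
\]
As before, the sum over $\la_1$ and $\la_4$ costs $O(1+\log_+(\mu/\la_3))$. The sum over $\la_2$ and $\la_3$ is then $O((\mu'/\mu)^{1/10})$. \qed

\section{Linearized wave maps outside the obstacle}

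We now return to $\Omega$. We work on a finite interval $[0,T]$ on which \eqref{LE} holds. Constants may depend on $\Kob$, $\M$ and the constant in \eqref{LE}, but not otherwise on $T$.

Choose $R$ with $\Kob\subset\{|x|<R/4\}$. Fix smooth cutoffs $\chi$ and $\chi_0$ that vanish for $|x|\le R$ and $|x|\le R/2$, and equal $1$ for $|x|\ge2R$ and $|x|\ge R$, respectively. Cover $\overline\Omega\cap\{|x|\le2R\}$ by finitely many small coordinate balls $B_j$, and let $\zeta_j\in C_0^\infty(B_j)$ sum to $1$ on this set. Either $3B_j\subset\Omega$ and the coordinates are Euclidean, or $B_j$ is centered on $\p\Omega$.

In the second case, let $x_1,x_2$ be coordinates of the nearest boundary point, and let $x_3=s-\frac12(\Delta s)s^2$, where $s$ is the distance to $\p\Omega$. Then $\Delta=g^{ik}\p_i\p_k+b^k\p_k$, and $g^{13}$, $g^{23}$ and $b^3=\Delta x_3$ vanish when $x_3=0$. We extend these three coefficients oddly in $x_3$, extend the others evenly, and modify them outside $3B_j$. This gives an elliptic operator on $\R^3$ all of whose coefficients are Lipschitz. Solutions of the Dirichlet problem, and their forcing terms, are extended oddly.

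Fix a small $\tau>0$ and let $I_n=[n\tau,(n+1)\tau]\cap[0,T]$. Let $C_{j,n}\supset I_n\times B_j$ be a truncated cone over $I_n$, with base $2B_j$, that lies in the domain of dependence of its base. We write $\|\cdot\|_{(\la),j,n}$ and $\|\cdot\|_{[\la],j,n}$ for the norms of Section 2 in the chart $j$, with $\mu_0=1$, minimized over all extensions from $C_{j,n}$ to $I_n\times\R^3$.

Away from the obstacle we use Section 2 for the Euclidean metric, after rescaling. Let $T_0\ge\max(T,1)$ be dyadic, take $\mu_0=T_0$, and set
\[
\|u\|^\flat_{(\la)}=\|u(T_0\,\cdot)\|_{(T_0\la)},\qquad\|F\|^\flat_{[\la]}=\|T_0^2F(T_0\,\cdot)\|_{[T_0\la]}.
\]
Similarly let $\|F\|^\flat_\N=T_0^{5/2}\|F(T_0\,\cdot)\|_\N$, and define $\|F\|^\flat_{\N^+}$ in the same way. Our global norm, and the corresponding norm at a fixed time, are
\begin{gather*}
\tn{w}_\la=\|\chi w\|^\flat_{(\la)}+\Bigl(\sum_{j,n}\|w\|^2_{(\la),j,n}+\|\chi w\|^2_{(\la),j,n}\Bigr)^{1/2},\\
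|w(t)|_\la=\la^{1/2}\|\p w(t)\|_2+\la^{-1/2}\|\nabla\p w(t)\|_2 .
\end{gather*}
If $\tn{u}_\mu\le1$, then \eqref{basic} holds on $[0,T]\times\Omega$.

Let $\phi^h$, $0\le h\le h_*$, be a smooth family of solutions of \eqref{wm} on $[0,T]$. Assume that $\phi^0\equiv p$ and that $\phi^h=p$ for large $x$. Starting from a fixed orthonormal frame at $p$, let $\mathbf e^h(t,x)$ be the frame obtained by parallel transport in $h$.

In this frame let $\psi^h$ and $\omega^h_\alpha$ be the components of $\p_h\phi$ and $\p_\alpha\phi$. Let $D_\alpha=\p_\alpha+A^h_\alpha$ be the covariant derivative, and let $\mathrm R^h$ be the curvature tensor. Then $\psi=0$ on $\p\Omega$, and
\begin{equation}\label{frame}
\p_h\omega_\alpha=\p_\alpha\psi+A_\alpha\psi,\qquad\p_hA_\alpha=\mathrm R(\psi,\omega_\alpha),\qquad D^\alpha\omega_\alpha=0 .
\end{equation}
The pair $\Xi_\alpha=(\omega_\alpha,A_\alpha)$ vanishes at $h=0$. Both $\psi^h$ and $\omega^h_0$ solve the linearized equation
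\begin{equation}\label{jac}
\square w=F:=-2A^\alpha\p_\alpha w-(\p^\alpha A_\alpha+A^\alpha A_\alpha)w-\mathrm R(w,\omega^\alpha)\omega_\alpha,\qquad w|_{\p\Omega}=0 .
\end{equation}
Since $A=0$ on $\p\Omega$, so is $F$. The odd extensions of smooth solutions are therefore locally in $W^{3,\infty}$. It follows that
\[
c(h)=\tn{\psi^h}_{e^h}
\]
is finite and continuous.

\begin{proposition}\label{apriori}
There is an $\eta>0$ with the following property. Suppose that $\int_0^hc(h')^2dh'\le\eta^2$, and let $\la=e^h$. Let $w$ be a smooth solution of \eqref{jac} at the parameter $h$ that vanishes for large $x$. Then $|\mathbf e^hw(t)|_\la\approx|w(t)|_\la$ for each $t$, and
\begin{equation}\label{ap}
\tn{w}_\la\ls|w(0)|_\la+\la^{1/2}T_0^{-1}\|w(0)\|_2 .
\end{equation}
\end{proposition}

We need two lemmas, which we prove afterwards. The first says that $F$ consists of the terms estimated in Theorem \ref{est}. In it we suppress finite sums over components.

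\begin{lemma}\label{structure}
Under the hypotheses of Proposition \ref{apriori}, with $\eta$ small,
\begin{multline}\label{F}
F=\iint_{h_1\le h_2\le h}\bigl(a_1\psi^{h_2}Q(\psi^{h_1},w)+a_2\,w\,Q(\psi^{h_1},\psi^{h_2})\bigr)\,dh_1dh_2\\
+\iiint_{h_1\le h_2\le h_3\le h}a_3\psi^{h_3}\,w\,Q(\psi^{h_1},\psi^{h_2})\,dh_1dh_2dh_3 .
\end{multline}
On $[0,T]\times\Omega$ the $\A_\la$ norms of $a_1$ and $a_2$ are $O(e^{(h_2-h_1)/100})$, and that of $a_3$ is $O(e^{(h_3-h_1)/100})$. Moreover, at each time,
\begin{equation}\label{Xi}
\|\Xi^h\|_3\ls\eta,\qquad\|\Xi^h\|_6+\|\p\Xi^h\|_2\ls\eta\la^{1/2}.
\end{equation}
\end{lemma}

\begin{lemma}\label{glue}
For the Euclidean metric, uniformly in $T_0$, the following hold.

{\rm(i)} If $G$ is supported in $|x|\le3R$, then $\|G\|^\flat_\N\ls\|G\|_{L^2L^2}$.

{\rm(ii)} If $G$ is supported in $I_n\times\{|x|\le3R\}$, then $\|G\|^\flat_\N$ is bounded by a multiple of the $\N$ norm of $G$ on $I_n$.

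{\rm(iii)} If $\square z=G$ on $[0,T]\times\R^3$ with zero data, then $\|z\|_{LE}\ls\|G\|^\flat_{\N^+}$.
\end{lemma}

\noindent{\bf Proof of Proposition \ref{apriori}.}
H\"older's and Sobolev's inequalities show that
\begin{equation}\label{mult}
|bw|_\la\ls|w|_\la\quad\text{if}\quad\|b\|_\infty+\|\p b\|_3\ls1,\quad\|\p b\|_6+\|\nabla\p b\|_2\ls\la^{1/2}.
\end{equation}
We have $|\p\mathbf e|\ls|\Xi|$ and $|\p^2\mathbf e|\ls|\p\Xi|+|\Xi|^2$. So \eqref{mult} applies to $\mathbf e^h$ and to its transpose, which proves the first assertion. From \eqref{jac} and \eqref{Xi} we also get $\|F(0)\|_2\ls\la^{1/2}|w(0)|_\la$ and
\begin{equation}\label{fixed}
\|\jx^{-2}F\|_2\ls\eta\bigl(\la\|\jx^{-2}(w,\p w)\|_2+\|\jx^{-2}\nabla\p w\|_2\bigr).
\end{equation}

\emph{The nonlinear terms.}
We regard $a_3\psi^{h_3}$ as a single coefficient. By \eqref{basic}, $\|\psi^{h_3}\|_{\A_\la}\ls c(h_3)$; for the approximation in \eqref{approx} take $\psi^{h_3}$ if $\nu\ge e^{h_3}$ and $0$ otherwise. After normalization this coefficient satisfies the hypotheses of \eqref{tri2} with $\mu_3=e^{h_3}$.

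In the chart $j$ we extend each coefficient evenly and multiply it by a cutoff equal to $1$ on $2B_j$. Each term of \eqref{F} then has three odd factors, so \eqref{F} represents the odd extension of $F$ on $C_{j,n}$.

For the exterior region we replace each coefficient $a$ by $\chi_0a+(1-\chi_0)\bar a(t)$, where $\bar a$ is the mean of $a$ over $R/2\le|x|\le R$. By Poincar\'e's inequality this preserves all the bounds on the coefficients, and those bounds are invariant under the rescaling. Let $F^\flat$ be \eqref{F} with these coefficients, and with $\psi^{h_1}$, $\psi^{h_2}$ and $w$ multiplied by $\chi$. Then $F^\flat=0$ for $|x|\le R$, and $F^\flat=F$ for $|x|\ge2R$.

Apply Theorem \ref{est} under the integral signs. The gains in \eqref{tri} and \eqref{tri2} dominate the growth of the coefficients, and Young's inequality gives
\[
\iint e^{-(h_2-h_1)/25}c(h_1)c(h_2)+\iiint e^{-(h_3-h_1)/25}c(h_1)c(h_2)c(h_3)\ls\eta^2 .
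\]
In the charts, the cutoffs $\zeta_j$ and $\chi$ can be included in the coefficients, and we sum over $n$ by the Schwarz inequality. With $\delta=\eta^2\tn{w}_\la$, the outcome is
\begin{equation}\label{NL}
\|F^\flat\|^\flat_{[\la]}+\sum_{j,n}\bigl(\|G\|_{[\la],j,n}+\|\zeta_jG\|_{[\la]}\bigr)\ls\delta,\qquad G=F,\ \chi F,\ F^\flat,
\end{equation}
where the last norm is taken on $I_n\times\R^3$ in the chart $j$.

\emph{Local energy.}
Write $F=F^\flat+\sum_{j,n}1_{I_n}\zeta_j(F-F^\flat)$. If $\tau$ is small, the Dirichlet wave generated by one term of the sum stays in $3B_j$ during $I_n$. There \eqref{lin} bounds its energy, and afterwards \eqref{LE} applies.

For $F^\flat$, let $z$ be the solution on $\R^3$ with zero data. Then $\square(\chi_0z)=F^\flat+[\square,\chi_0]z$, so Lemma \ref{glue}(iii) and \eqref{LE} bound the corresponding Dirichlet wave. The same reasoning applies to $\p_tw$, which also vanishes on $\p\Omega$. Hence
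\[
\la^{1/2}\|w\|_{LE}+\la^{-1/2}\|\p_tw\|_{LE}\ls|w(0)|_\la+\delta .
\]
We now apply elliptic regularity to $\jx^{-2}w$, using $\Delta w=\p_t^2w-F$, and absorb the last term of \eqref{fixed}. This gives
\begin{equation}\label{LE2}
\la^{1/2}\|w\|_{LE}+\la^{-1/2}\|\p w\|_{LE}\ls|w(0)|_\la+\delta .
\end{equation}

\emph{The cones.}
Let $\tilde F$ be an extension of $F$ from $C_{j,n}$, and let $\tilde\zeta\in C_0^\infty(3B_j)$ equal $1$ on $2B_j$. On $I_n\times\R^3$ solve
\[
(\p_t^2-g^{ik}\p_i\p_k-b^k\p_k)z=\tilde F,
\]
with the Cauchy data of $\tilde\zeta w$ at time $n\tau$. Then $z=w$ on $C_{j,n}$. The coefficients are Lipschitz, so $Pz=\tilde F+O(|\nabla z|)$ and $P\p z=\p\tilde F+O(|\nabla\p z|+|\nabla z|)$. One justifies the differentiation by first mollifying $\tilde F$ in $x$. By \eqref{lin} and Gronwall's inequality,
\[
\|w\|_{(\la),j,n}\ls|\tilde\zeta w(n\tau)|_\la+\|F\|_{[\la],j,n}.
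\]
We treat $\chi w$ in the same way, using $\square(\chi w)=\chi F+[\square,\chi]w$. By \eqref{NL} and \eqref{LE2}, the sum over cones in $\tn{w}_\la$ is $O(|w(0)|_\la+\delta)$.

\emph{The exterior.}
Finally,
\[
\square(\chi w)=F^\flat+\sum_j\zeta_j(\chi F-F^\flat)+[\square,\chi]w .
\]
We estimate the right side and its first derivatives in $\|\cdot\|^\flat_\N$. For the middle term we use Lemma \ref{glue}(ii) on each $I_n$, together with \eqref{NL}. For the last term we use Lemma \ref{glue}(i) and \eqref{LE2}. The rescaled form of \eqref{lin} then bounds $\|\chi w\|^\flat_{(\la)}$ by the right side of \eqref{ap} plus $O(\delta)$. For small $\eta$ the terms $O(\delta)$ can be absorbed. \qed

\medskip
\noindent{\bf Proof of Lemma \ref{structure}.}
By \eqref{frame}, $\p_h\Xi_\alpha=L\Xi_\alpha+(\p_\alpha\psi,0)$. The matrix $L$ is linear in $\psi$, and its coefficients are smooth functions on the compact frame bundle. Let $\Phi(h'',h')$ be the propagator of $L$. For small $\eta$,
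\[
|\Phi(h'',h')|\le\exp\Bigl(C\int_{h'}^{h''}c\Bigr)\ls e^{(h''-h')/1000},
\]
and we have
\begin{equation}\label{duh}
\Xi^{h''}_\alpha=\int_0^{h''}\Phi(h'',h')(\p_\alpha\psi^{h'},0)\,dh' .
\end{equation}
Put $\tilde c(h'')=\int_0^{h''}e^{-(h''-h')/4}c(h')\,dh'$, which is $O(\eta)$ in $L^2\cap L^\infty(0,h)$. By \eqref{basic},
\begin{equation}\label{Xi2}
\|\Xi^{h'}\|_{L^4L^{12}\cap L^\infty L^6}\ls e^{h'/2}\tilde c(h').
\end{equation}

Next, $\|A\|_3\ls\int\|\psi\|_6\|\omega\|_6\,dh'\ls\int c\,\tilde c\ls\eta^2$. Hence $\p_h\omega$ is $O(e^{-h'/2}c(h'))$ in $L^2$ and $O(e^{h'/2}c(h'))$ in $L^6$. Since $(L^2,L^6)_{1/2,2}\subset L^3$, we get $\|\omega\|_3\ls\eta$. Also
\[
|\p L|\ls|\p\psi|+|\psi||\Xi|,
\]
so the differentiated equation for $\Xi$ has a forcing term that is $O(e^{h'/2}c(h'))$ in $L^2$. This completes the proof of \eqref{Xi}.

To obtain \eqref{F}, insert \eqref{duh} in $A_\alpha=\int_0^h\mathrm R(\psi,\omega_\alpha)\,dh_2$. This puts $A^\alpha\p_\alpha w$ in the form of the first term. The rest of $F$ is $w$ times the quantities $\p^\alpha A_\alpha$ and $\Xi^\alpha\otimes\Xi_\alpha$, with coefficients that are smooth functions of $\mathbf e^h$. Now $\p_\alpha\mathrm R$ is linear in $\Xi_\alpha$, and $\p^\alpha\omega_\alpha=-A^\alpha\omega_\alpha$. So the $h$-derivative of each of the two quantities is a sum of terms
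\[
b\,\p^\alpha\psi\,\Xi_\alpha\qquad\text{and}\qquad b\,\psi\,\Xi^\alpha\Xi_\alpha,
\]
where $b$ is a smooth function of the frame. Integrating in $h$ and inserting \eqref{duh} gives the second and third terms of \eqref{F}.

Each $a_i$ is thus a sum of products of smooth functions of frames $\mathbf e^{h'}$, $h'\le h$, with at most two entries of propagators. The parameters of the propagators lie in $[h_1,h_2]$ for $a_1$ and $a_2$, and in $[h_1,h_3]$ for $a_3$. Given $\nu$, let $s=\min(h,\log_+\nu)$, and define $a_\nu$ by replacing each parameter $h'$ by $\min(h',s)$. Up to the stated exponential factor,
\[
|a-a_\nu|\ls\int_s^h|\psi^{h'}|\,dh',\qquad|\p a_\nu|\ls\sum|\Xi^{h'}|+\int_0^s|\p L|\,dh',
\]
where the sum has boundedly many terms, all with $h'\le s$. By \eqref{basic} and \eqref{Xi2} this gives \eqref{approx}. The case $\nu=\la$ gives the bound for $\p a$. \qed

\medskip
\noindent{\bf Proof of Lemma \ref{glue}.}
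We use the original variables, in which the dyadic frequencies are $\nu\ge T_0^{-1}$. Let $v$ have frequency $\nu$ and norm $1$ in the rescaled space $S_\nu$, and put $\ell=\min(\nu,1)$. We claim that
\begin{equation}\label{le}
\sum_n\sup_{n\le t\le n+1}\|\jx^{-2}v(t)\|_2^2\ls\ell^2 .
\end{equation}
If $\nu T_0\ls1$ this is Bernstein's inequality. Otherwise take $\theta=\theta_0$. The $(\ka,2C_0)$-curves satisfy $\Gamma'\cdot\ka\ge\frac12$. So for each $x_0$, a small multiple of $\ell(1+\theta_0\ell|x-x_0|)^{-4}$ is an admissible weight for every sector.

For $|t|\le1/\ell$ the operator $e^{-itH}$ is bounded on the corresponding weighted $L^2$ space. Hence, if $J$ runs over consecutive intervals of length $1/\ell$, the flux and $V^2$ bounds give
\[
\sum_J\sup_{t\in J}\|(1+\ell|x-x_0|)^{-2}v(t)\|_2^2\ls1 .
\]
For $\nu\ge1$ this is \eqref{le}. For $\nu<1$ it implies, by Bernstein's inequality, that $\sum_n\sup|v(t,x_0)|^2\ls\nu^2$. We integrate this against $\langle x_0\rangle^{-4}$.

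Different frequencies $\nu\ge1$ are almost orthogonal in $L^2(\jx^{-4}dx)$. So \eqref{le} and duality give (i), since the embedding $L^{3/2}\subset\dot H^{-1/2}$ handles the second part of the norm.

For (iii) write $G=G'+G''$ as in the definition of $\N^+$. The term $G''$ is handled by the free case of \eqref{LE} and Duhamel's formula. For $G'$, Proposition \ref{half} bounds the half-wave of $\Delta_\nu z$ by $C\nu^{-1}\|\Delta_\nu G'\|_{N_\nu}$. We then sum \eqref{le}, in $\ell^2$ over $\nu>1$ and in $\ell^1$ over $\nu\le1$.

For (ii), note that when $\nu>1$ every weight admissible at unit scale is, after extension by zero, admissible at scale $T_0$. So the restriction to $I_n$ of a test function has bounded norm at unit scale. The frequencies $\nu\le1$ are estimated in $L^1L^2$. Finally, $H^{-1/2}$ controls $\dot H^{-1/2}$ for functions supported in a fixed ball. \qed

\section{Global Existence and Scattering: Proof of Theorems \ref{main} and \ref{main2}}

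We use the standard local theory (see \cite{KSS2} and \cite{ShSt}). Admissible data give a unique smooth solution of \eqref{wm} with values in $\M$. It propagates with speed one, and it continues as long as $\|\p\phi\|_\infty$ remains bounded. For a smooth family of admissible data, the lifespan is lower semicontinuous and the solution depends smoothly on the parameter.

\begin{lemma}\label{path}
If $\varepsilon_0$ is small, there is a smooth family of admissible data $(\phi_0^h,\phi_1^h)$, $0\le h\le h_*$, equal to $(p,0)$ outside a fixed ball, that joins $(p,0)$ to $(\phi_0,\phi_1)$ and satisfies
\[
\int_0^{h_*}c_0(h)^2\,dh\ls\varepsilon^2,\qquad c_0(h)=|\p_h\phi^h(0)|_{e^h}.
\]
\end{lemma}

\noindent{\bf Proof.}
By the definition of $E_{3/2}$ we can write $(\phi_0-p,\phi_1)=\sum_{k\ge0}z_k$ with
\[
\sum_k\bigl(e^k\|z_k\|_{E_1}^2+e^{-k}\|z_k\|_{E_2}^2\bigr)\ls\varepsilon^2 .
\]
As the data lie in $E_2$, a sufficiently remote tail may be combined into a single term. By density we may take the finitely many $z_k$ to be smooth with bounded support. Switching on $z_k$ smoothly during $k<h<k+1$, we get a path $(f_0^h,f_1^h)$. With $\la=e^h$ it satisfies
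\[
\|(\nabla f_0^h,f_1^h)\|_3\ls\varepsilon,\qquad\|(f_0^h,f_1^h)\|_{E_2}\ls\varepsilon\la^{1/2},\qquad\|\phi_0-p-f_0^h\|_6\ls\varepsilon\la^{-1/2}.
\]
Average $|p+f_0^h(x)-\phi_0(y)|$ over the points $y\in\Omega$ with $|y-x|<1/\la$. By Morrey's inequality the result is $O(\varepsilon)$, so $p+f_0^h$ stays within $O(\varepsilon)$ of $\M$. Let $\mathrm{pr}$ be the nearest point projection to $\M$, and put
\[
\phi_0^h=\mathrm{pr}(p+f_0^h),\qquad\phi_1^h=\mathrm{pr}'(p+f_0^h)f_1^h .
\]
The bound for $c_0$ follows from \eqref{mult}.

These data equal $(p,0)$ on $\p\Omega$, and it remains to arrange the higher compatibility conditions. Use a chart of $\M$ at $p$, and let $s$ be the distance to $\p\Omega$. The conditions prescribe in turn $\p_s^2\phi_0^h,\p_s^2\phi_1^h,\p_s^4\phi_0^h,\p_s^4\phi_1^h,\dots$ on $\p\Omega$, each in terms of the preceding ones and of odd normal derivatives of lower order.

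As in Borel's lemma, we satisfy them by adding to each datum a series $\sum_{k\ge1}s^{2k}\beta(s/\delta_k)q_k(h,x')$. Here $\beta$ is a cutoff equal to $1$ near $0$, and the $q_k$ are smooth on $[0,h_*]\times\p\Omega$. If the $\delta_k$ are small enough, the series is smooth, and it and its $h$-derivative are as small as we like in $H^2$. The $q_k$ vanish at $h=0$ and $h=h_*$, where the data are already admissible. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{main}.}
Let $\phi^h$ be the solutions with the data of Lemma \ref{path}. Let $T_*>0$ be the least of their lifespans, and fix $T<T_*$. Take $T_0$ so large that the last term of \eqref{ap}, with $w=\psi^h$, is at most $\varepsilon e^{-h}$ for all $h\le h_*$. As long as $\int_0^hc^2\le\eta^2$, Proposition \ref{apriori} gives
\begin{equation}\label{env}
c(h)\ls c_0(h)+\varepsilon e^{-h},
\end{equation}
and hence $\int_0^hc^2\ls\varepsilon^2$. If $\varepsilon_0\ll\eta$, continuity in $h$ shows that \eqref{env} holds on all of $[0,h_*]$.

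We may therefore apply Proposition \ref{apriori} to $w=\omega^h_0$, for which $\mathbf e^hw=\p_t\phi^h$. This bounds $\p\p_t\phi^h$ in $H^1$, with a constant that depends on the data but not on $T$. In particular $\p_t\phi^h$ is bounded, and $\p_t^2\phi^h$ is bounded in $L^2\cap L^6$.

By \eqref{Xi}, $\p\phi^h$ is bounded in $L^3\cap L^6$. So $\Delta\phi^h=\p_t^2\phi^h+O(|\p\phi^h|^2)$ is bounded in $L^3$. Elliptic regularity bounds $\nabla\phi^h$ in $L^{12}$ on unit balls. Then $\Delta\phi^h$ is bounded in $L^6$ on unit balls, and so $\nabla\phi^h$ is bounded. These bounds are uniform as $T\to T_*$, which forces $T_*=\infty$.

Next, we have
\begin{equation}\label{sum}
\phi-p=\int_0^{h_*}\mathbf e^h\psi^h\,dh .
\end{equation}
At any time, the Cauchy data of the integrand are $O(e^{-h/2}c(h))$ in $E_1$ and $O(e^{h/2}c(h))$ in $E_2$. Its $L^4L^\infty$ norm is $O(e^{-h/4}c(h))$. Real interpolation and \eqref{env} now give \eqref{bounds}.

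It remains to prove \eqref{scatter}. Fix $h$, and let
\[
U_\nu=\Delta_\nu(\chi\psi^h)+i|D|^{-1}\Delta_\nu\p_t(\chi\psi^h),\qquad\nu\in2^{\mathbb Z},
\]
where the decomposition is now the homogeneous one. We use \eqref{U}, \eqref{dyadic} and \eqref{env}, and let $T$ and $T_0$ tend to infinity. This shows that the $2$-variations on $\R_+$ of the functions $\nu e^{it|D|}U_\nu$, and their suprema in $L^2$, are square summable in $\nu$. Each of these functions therefore has a limit as $t\to\infty$, and so $\chi\psi^h$ approaches a free wave $v^h$ in energy.

By \eqref{LE2}, $(1-\chi)\psi^h\to0$ in energy. Thus $\|\p(\psi^h-v^h)(t)\|_{L^2(\Omega)}\to0$. Free waves of finite energy tend to zero in $L^6$, and $\nabla\psi^h$ is bounded in $L^6$. So $\psi^h(t)\to0$ in $L^6\cap L^\infty$, and dominated convergence gives $\mathbf e^h(t)\to\mathbf e^0$ uniformly. Consequently
\[
\p(\mathbf e^h\psi^h)-\mathbf e^0\p\psi^h=(\mathbf e^h-\mathbf e^0)\p\psi^h+O(|\Xi^h||\psi^h|)\to0\quad\text{in }L^2(\Omega).
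\]
With $v=\int_0^{h_*}\mathbf e^0v^h\,dh$, we conclude from \eqref{sum} that $\p(\phi-v)(t)\to0$ in $L^2(\Omega)$. By \eqref{env} and weak lower semicontinuity, $\p\phi$ and $\p v$ are bounded in $H^1$. Interpolation gives \eqref{scatter}. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{main2}.}
For any obstacle, the energy inequality gives \eqref{LE} on $[0,T]$ with a constant depending on $T$. That was the only use of nontrapping. The preceding argument therefore shows that $T_*>T$, and that \eqref{bounds} holds on $[0,T]$. \qed

\end{document}
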